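# The Rudin–Shapiro polynomials: irreducibility, zeros, and a semicircle law for level crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_k$ be the Rudin–Shapiro polynomial of degree $n-1$, where $n=2^k$. We prove that for $k\ge2$ it is irreducible over $\mathbb Q$, apart from the factor $1+z$ when $k$ is odd. Hence it has no zero on the unit circle other than $-1$. We also prove that $n/2+o(n)$ of its zeros lie in the unit disk, and that $|P_k(e^{it})|^2=(1+\eta)n$ has $\kappa n\sqrt{1-\eta^2}+o(n)$ solutions in a period, for an explicit constant $\kappa\in[1,1.089]$. Together with two estimates for Mahler measures, these results answer all the questions in two problem lists of Erdélyi.

## 1. Introduction

The Rudin–Shapiro polynomials are defined by $P_0=Q_0=1$ and
$$P_{k+1}=P_k+z^{2^k}Q_k,\qquad Q_{k+1}=P_k-z^{2^k}Q_k .$$
Throughout, $n=2^k$. Both $P_k$ and $Q_k$ have degree $n-1$ and coefficients $\pm1$. We use the standard identities [1, Ch. 4]
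$$|P_k(z)|^2+|Q_k(z)|^2=2n\quad(|z|=1),\qquad Q_k(z)=\pm z^{n-1}P_k(-1/z).\tag{1}$$

### Previous results

**Zeros and factors.** Brillhart [2] proved that $P_k$ has exactly one real zero for $k\ge1$. Brillhart, Lomont and Morton [3] proved that $P_k$ and $Q_k$ vanish at no root of unity other than $\pm1$. I know of no earlier proof of irreducibility for infinitely many $k$.

Rodgers [9] proved the conjectures of Saffari and Montgomery: the values $P_k(e^{it})/\sqrt{2n}$ equidistribute in the unit disk. Erdélyi [5] deduced that $P_k$ has $o(n)$ zeros on the unit circle. He asked whether $-1$ is the only possible such zero, and whether half of the zeros lie in the open disk. Even a lower bound $cn$ for the number of zeros in the disk was open. See [5, Problems 2.10–2.13] and [8, Problems 5.1–5.3].

**Oscillation.** Let $N_k(I,\eta)$ be the number of distinct solutions $t\in I$ of
$$|P_k(e^{it})|^2=(1+\eta)n .$$
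On the full period, Erdélyi [6] obtained at least $n/4+1$ solutions for $\eta=0$, and at least $(1/2-|\eta|-o(1))n/2$ for $|\eta|<1/2$. For $\eta$ near $\pm1$ he gave a lower bound of order $(1-|\eta|)n$ and an upper bound of order $(1-|\eta|)^{1/2}n$ [5]. For $\eta=0$ and a general interval, the count lies between $n|I|/(8\pi)$ and $n|I|/\pi$, up to $O(\sqrt{n\log n})$ [7].

### New results

Put $\widetilde P_k=P_k$ for even $k$, and $\widetilde P_k=P_k/(1+z)$ for odd $k$.

**Theorem 1.** *For every $k\ge2$, the polynomial $\widetilde P_k$ is irreducible over $\mathbb Q$. Equivalently, by (1), $Q_k$ is irreducible for even $k\ge2$, and $Q_k/(1-z)$ is irreducible for odd $k\ge3$.*

**Corollary 2.** *For even $k$, neither $P_k$ nor $Q_k$ vanishes on the unit circle. For odd $k$, their only zeros on the unit circle are a simple zero of $P_k$ at $-1$ and a simple zero of $Q_k$ at $1$.*

**Theorem 3.** *Each of $P_k$ and $Q_k$ has $n/2+o(n)$ zeros in the open unit disk.*

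**Theorem 4.** *The limit*
$$\kappa=\lim_{k\to\infty}\frac1{2\pi}\int_0^{2\pi}\Big|\sum_{r=0}^{k-1}4^{-r}\big(P_r\overline{Q_r}\big)\big(e^{i2^{k-r}t}\big)\Big|\,dt$$
*exists, and $1\le\kappa\le\sqrt{32/27}<1.089$. Uniformly in $\eta\in[-1,1]$ and in intervals $I\subset[0,2\pi)$,*
$$N_k(I,\eta)=\kappa\,\frac{|I|}{2\pi}\sqrt{1-\eta^2}\;n+o(n).$$
*The same holds with multiplicities, and for $Q_k$.*

In particular, Theorem 4 answers [5, Problem 2.9].

Let $M_0(f,I)$ denote the geometric mean of $|f(e^{it})|$ over $t\in I$. The next theorem answers [8, Problems 5.4 and 5.5]. Its first part was known for $|I|\ge(\log n)^{3/2}n^{-1/2}$; see [4] and [8, Theorem 1.3].

**Theorem 5.** *There is an absolute constant $c>0$ such that $M_0(P_k,I)\ge c\sqrt n$ whenever $k\geq 1$ and $|I|\ge2/n$. Moreover, $M_0(|P_k|^2-n,[0,2\pi])\sim n/e$. The same holds for $Q_k$.*

Section 2 proves Theorem 1 and Corollary 2. Over $\mathbb Q_2$ the polynomial $\widetilde P_k$ has $\lfloor k/2\rfloor$ irreducible factors $g$, so its Newton polygon alone cannot give irreducibility. The main step is to compute the exact 2-adic distance from $g(1)/g(i)$ to $1$, for every factor but the smallest. These distances are distinct, so they cannot cancel in a product. For a rational factor, however, the same ratio would have to be a unit of $\mathbb Z[i]$.

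Sections 3 and 4 prove Theorems 3–5.

## 2. Irreducibility

Put $w_j=z^{2^j}$ and $P_{-1}=1$. Since $P_j+Q_j=2P_{j-1}$, we have the known recurrence [3]
$$P_{j+1}=(1-w_j)P_j+2w_jP_{j-1}\qquad(j\ge0).\tag{2}$$
Where $w_j=1$, it reads $P_{j+1}=2P_{j-1}$. Hence $P_k(1)=2^{\lceil k/2\rceil}$, and $P_k(-1)=0$ for odd $k$. Since $P_1(i)=1+i$ and $P_2(i)=2i$, we also get:
$$P_k(1)\text{ and }P_k(i)\text{ are units of }\mathbb Z[i]\text{ times powers of }1+i.\tag{3}$$
For $k\ge2$, the first two coefficients of $P_k$ equal $1$, and the last two are opposite in sign.

### 2.1. A Gauss valuation

Let $v$ be the valuation on $\overline{\mathbb Q}_2$ with $v(2)=1$. Embed $\mathbb Q(i)$ in $\overline{\mathbb Q}_2$; then $v(1-i)=1/2$.

Fix $m\ge1$, and put $N=2^m$ and $x=z-1$. The formula
$$V\Big(\sum c_jx^j\Big)=\min_j\big(v(c_j)+j/N\big)$$
defines a valuation on $\overline{\mathbb Q}_2[z]$, which extends to rational functions. **In Section 2 only**, $O(2^c)$ denotes a rational function with $V\ge c$, and $o(2^c)$ denotes one with $V>c$. For example, $z$, $w_j$ and $-1$ are all $1+o(1)$.

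We have
$$1-w_j=x^{2^j}(1+o(1))\quad(j\le m),\qquad V(1-w_j)=j-m+1\quad(j\ge m).\tag{4}$$
The first statement follows from $w_j-1\in x^{2^j}+2x\mathbb Z[x]$. For $j\ge m$, the same inclusion gives $V(1+w_j)=1$, because the constant term in $x$ is $2$. The second statement follows by induction.

Let $A_j,B_j$ ($j\ge m-1$) be the solutions of the recurrence (2) with
$$(A_{m-1},A_m)=(0,1),\qquad (B_{m-1},B_m)=(1,0).$$
They are polynomials in $z^N$, and
$$P_j=A_jP_m+B_jP_{m-1}.\tag{5}$$

**Lemma 6.** *We have $P_m=x^{N-1}(1+o(1))$. Suppose that $k>m$ and $k\equiv m\pmod2$, and put*
$$K=(2w_{m+1})(2w_{m+3})\cdots(2w_{k-1}).$$
*Then*
$$P_k=KP_m\big(1+O(2^{3/2})\big),\qquad B_k=Kz^{-N}(1-z^{2N})\big(1+O(2^{3/2})\big).$$

*Proof.* The ratios $\rho_j=P_{j+1}/P_j$ satisfy $\rho_0=2+x$ and
$$\rho_j=1-w_j+2w_j/\rho_{j-1}.$$
By induction, $\rho_j=x^{2^j}(1+o(1))$ for $j\le m-1$. Indeed, the last term above has valuation $1-2^{j-1-m}$, which exceeds $V(1-w_j)=2^{j-m}$. This proves the first assertion. One more step gives $V(\rho_m)=1/2$.

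Now let $(y_j)$ be any solution of (2). Suppose that, for some $j\ge m$,
$$y_j\ne0,\qquad V(y_{j+1}/y_j)\ge m-j+\tfrac12.\tag{6}$$
By (4),
$$y_{j+2}=2w_{j+1}y_j\Big(1+\frac{1-w_{j+1}}{2w_{j+1}}\cdot\frac{y_{j+1}}{y_j}\Big)=2w_{j+1}y_j\big(1+O(2^{3/2})\big).\tag{7}$$
It follows that
$$y_{j+3}/y_{j+2}=1-w_{j+2}+2w_{j+2}\,y_{j+1}/y_{j+2}$$
has valuation at least $m-j+1/2$. So (6) holds at $j+2$, and (7) can be iterated.

For $y=P$, condition (6) holds at $j=m$. This gives the formula for $P_k$.

For $y=B$, we have $B_{m+1}=2w_m$ and
$$B_{m+2}=2w_{m+1}\,z^{-N}(1-z^{2N}),\qquad \frac{B_{m+3}}{B_{m+2}}=1-w_{m+2}+\frac{2w_{m+2}}{1-w_{m+1}}.$$
The last ratio has valuation $-1$, so (6) holds at $j=m+2$. This gives the formula for $B_k$. ∎

**Lemma 7.** *For $k\ge2$,*
$$\widetilde P_k=\pm\prod_{\substack{2\le\ell\le k\\ \ell\equiv k\ (2)}}g_\ell ,$$
*where $g_\ell\in\mathbb Z_2[z]$, which also depends on $k$, is monic and irreducible of degree $d_\ell=3\cdot2^{\ell-2}$. Every zero $\alpha$ of $g_\ell$ satisfies $v(\alpha-1)=1/d_\ell$.*

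*Proof.* For $1\le m\le k$ with $m\equiv k\pmod 2$, Lemma 6 gives
$$P_k=2^{(k-m)/2}x^{2^m-1}(1+o(1)).$$
So $(2^m-1,(k-m)/2)$ is a vertex of the Newton polygon of $P_k(1+x)$. The left endpoint of the polygon is $(0,\lceil k/2\rceil)$.

Successive heights in this list differ by $1$. All vertices have integer height and the polygon is strictly decreasing, so there are no other vertices. The edges therefore have height $1$ and lengths $d_\ell$. For odd $k$ there is one more edge, of length $1$, which accounts for the zero $-1$. An edge of height $1$ corresponds to an irreducible factor. ∎

### 2.2. The values of the local factors at $1$ and $i$

Call $\alpha\in\overline{\mathbb Q}_2$ *inner* if $v(\alpha-1)>1/N$, and *outer* if $v(\alpha-1)<1/N$.

Let $f$ be a rational function each of whose finite poles is inner or outer. Write $f=f_++f_-$, where $f_-$ is the sum of the principal parts at the inner poles. Then
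$$V(f)=\min\big(V(f_+),V(f_-)\big),\qquad v(f_+(1))\ge V(f).\tag{8}$$

This is a simple case of the $p$-adic Mittag-Leffler decomposition. To prove it, expand each $1/(z-\alpha)$ as a geometric series, in $(\alpha-1)/x$ for inner $\alpha$ and in $x/(\alpha-1)$ for outer $\alpha$. Then $f$ becomes a Laurent series $\sum_{j\in\mathbb Z} c_jx^j$ with $v(c_j)+j/N\to\infty$ as $|j|\to\infty$. On the ring of such series, $\min_j(v(c_j)+j/N)$ is a valuation. It agrees with $V$ on polynomials, and hence on $f$ and $f_\pm$. Finally, $f_-$ is the part with $j<0$, and $f_+(1)=c_0$.

**Proposition 8.** *Let $2\le m\le k-2$ with $m\equiv k\pmod2$, and put $C_m=g_{m+2}g_{m+4}\cdots g_k$. Then*
$$v\Big(\frac{C_m(1)}{C_m(i)}-1\Big)=m.$$

*Proof.* Since $v(1-i)>1/N$, multiplication by $i$ preserves the set of inner points and the set of outer points. For every $\alpha$ we have $V(iz-\alpha)\le1/N$, so
$$\frac{z-\alpha}{iz-\alpha}=1+\frac{(1-i)z}{iz-\alpha}=1+o(1).$$
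Hence every nonzero rational function $f$ satisfies
$$f(z)/f(iz)=1+o(1).\tag{9}$$
In particular, $V$ is invariant under $z\mapsto iz$. We study
$$\Phi(z)=\frac{P_k(z)P_m(iz)}{P_k(iz)P_m(z)}.$$

*Step 1: the main term of $\Phi-1$.* Put
$$\Delta_j=P_{j-1}(z)P_j(iz)-P_{j-1}(iz)P_j(z).$$
From $P_1=1+z$ and $P_2=P_1+z^2(1-z)$ we get $\Delta_2=-2z^2(1-iz^2)$. For $j\ge2$, the monomial $w_j$ is invariant under $z\mapsto iz$, so (2) gives $\Delta_{j+1}=-2w_j\Delta_j$. Thus
$$\Delta_m=(-2)^{m-1}z^{N-2}(1-iz^2).$$
The polynomials $A_k$, $B_k$ and $K$ are also invariant under $z\mapsto iz$. By (5) and Lemma 6,
$$\Phi-1=\frac{B_k\Delta_m}{P_k(iz)P_m(z)}=(-2)^{m-1}\,T\,\big(1+O(2^{3/2})\big),$$
where
$$T=\frac{(1-z^{2N})(1-iz^2)}{z^2P_m(z)P_m(iz)}.$$
By (4) and Lemma 6, $V(T)\ge2-2(N-1)/N>0$. Therefore
$$V(\Phi-1)>m-1,\qquad \Phi-1=(-2)^{m-1}T+o(2^m).\tag{10}$$

*Step 2: separating inner and outer zeros.* Put $F=P_k/C_m$. By Lemma 7, the zeros of $C_m$ are outer. Both $F$ and $P_m$ have degree $N-1$ and only inner zeros. Write $\Phi=(1+\phi)(1+\psi)$, where
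$$1+\phi=\frac{C_m(z)}{C_m(iz)},\qquad 1+\psi=\frac{F(z)P_m(iz)}{F(iz)P_m(z)}.$$
The poles of $\phi$ are outer. The poles of $\psi$ are inner, and $\psi(\infty)=0$. So $(\phi+\psi)_+=\phi$ and $(\phi+\psi)_-=\psi$.

Let $\mu=\min(V(\phi),V(\psi))$. By (9), $\mu>0$. By (8), $V(\phi+\psi)=\mu$, while $V(\phi\psi)\ge2\mu$. Hence $\mu=V(\Phi-1)>m-1$, and so
$$V(\phi\psi)>2m-2\ge m.$$
Now (10) gives $\phi+\psi-(-2)^{m-1}T=o(2^m)$. The poles of $T$ are inner, apart from the outer pole $0$ and the pole at infinity. So (8) applies and yields
$$v\big(\phi(1)-(-2)^{m-1}T_+(1)\big)>m.\tag{11}$$

*Step 3: computing $T_+$.* The function $T_+$ is the principal part of $T$ at $0$ plus the polynomial part of $T$.

At $0$ we have $P_m(z)P_m(iz)=1+(1+i)z+\cdots$. So the principal part is $z^{-2}-(1+i)z^{-1}$.

At infinity put $u=1/z$. Then $P_m(z)=\pm z^{N-1}(1-u+\epsilon u^2+\cdots)$ with $\epsilon=\pm1$. Since $i^{N-1}=-i$, for either value of $\epsilon$ we get
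$$P_m(z)P_m(iz)=-iz^{2N-2}\big(1-(1-i)u-iu^2+\cdots\big).$$
With dots denoting terms of order at least $u^3$,
$$T=-z^2\,\frac{1+iu^2+\cdots}{1-(1-i)u-iu^2+\cdots}=-z^2\big(1+(1-i)u+0\cdot u^2+\cdots\big).$$
Thus
$$T_+=z^{-2}-(1+i)z^{-1}-(1-i)z-z^2,\qquad T_+(1)=-2.$$
By (11), $v(\phi(1))=m$, as claimed. ∎

*Example.* For $k=4$ one finds $g_2\equiv z^3+3z^2+7z+3\pmod{16}$. So $g_2(1)\equiv14$ and $g_2(i)\equiv6i$. Since $P_4(1)=4$ and $P_4(i)=4i$, this gives $C_2(1)/C_2(i)\equiv3/7\equiv5\pmod 8$, in agreement with the proposition.

### 2.3. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Put $C_k=1$. For $\ell\ge4$ we have $g_\ell=C_{\ell-2}/C_\ell$, so Proposition 8 gives
$$v\big(g_\ell(1)/g_\ell(i)-1\big)=\ell-2.\tag{12}$$

Suppose that $\pm\widetilde P_k$ is a product of two nonconstant monic polynomials in $\mathbb Z[z]$. Each is a product of some of the $g_\ell$. One of them, say $G$, does not contain the factor of smallest index, which is $g_2$ or $g_3$. Let $\ell\ge4$ be the smallest index occurring in $G$, and put $\gamma=G(1)/G(i)$. The valuations in (12) are positive and distinct, so
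$$v(\gamma-1)=\ell-2\in[2,\infty).$$
In particular, $v(\gamma)=0$.

On the other hand, $G(1)$ divides $P_k(1)$ and $G(i)$ divides $P_k(i)$ in $\mathbb Z[i]$. By (3), $\gamma$ is a unit of $\mathbb Z[i]$ times an integer power of $1+i$. Since $v(\gamma)=0$, we have $\gamma\in\{1,-1,i,-i\}$. Then $v(\gamma-1)\in\{\infty,1,1/2\}$, a contradiction. ∎

*Proof of Corollary 2.* The cases $k\le1$ are clear. Let $k\ge2$, and suppose that $\widetilde P_k(\alpha)=0$ with $|\alpha|=1$. Then $1/\alpha=\bar\alpha$ is also a zero. By irreducibility, $\widetilde P_k$ equals its reciprocal polynomial up to sign, and hence so does $P_k$. This is impossible, because the first two coefficients of $P_k$ are equal and the last two are opposite. The statement for $Q_k$ follows from (1). ∎

## 3. Local behaviour on the unit circle

From now on, $O$ and $o$ have their usual meanings. We write $\mathbb E$ for expectation, with $t$ uniform on $[0,2\pi)$. Put
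$$\xi_k(t)=\begin{pmatrix}p_k(t)\\q_k(t)\end{pmatrix}=\frac1{\sqrt{2n}}\begin{pmatrix}P_k(e^{it})\\Q_k(e^{it})\end{pmatrix},\qquad U(t)=\frac1{\sqrt2}\begin{pmatrix}1&e^{it}\\1&-e^{it}\end{pmatrix}.$$
Then $\xi_k=U_k\xi_0$, where $U_k(t)=U(2^{k-1}t)\cdots U(2t)U(t)$ is unitary. Define
$$h_k=|p_k|^2-|q_k|^2=\frac{|P_k(e^{it})|^2}{n}-1,\qquad\sigma_k=2\bar p_kq_k .$$
The point $(h_k,\sigma_k)$ lies on the unit sphere $S^2\subset\mathbb R\times\mathbb C$. It corresponds to the line $\mathbb C\xi_k$ under the usual identification of $\mathbb{CP}^1$ with $S^2$. The recursion gives
$$h_{k+1}=\operatorname{Re}(e^{int}\sigma_k),\qquad\sigma_{k+1}=h_k-i\operatorname{Im}(e^{int}\sigma_k).\tag{13}$$
Here $(h_0,\sigma_0)=(0,1)$ and $(h_1,\sigma_1)=(\cos t,-i\sin t)$. By induction, $h_k$ and $\sigma_k$ change sign under $t\mapsto t+\pi$ for $k\ge1$.

By Bernstein's inequality, the $j$th derivatives of $p_k$, $q_k$ and $h_k$ are bounded by $n^j$.

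### 3.1. A formula for the derivative

We have $U'=i(I-\xi_0\xi_0^*)U$. Differentiating the product $U_k\xi_0$ therefore gives
$$\xi_k'(t)=in\sum_{r=0}^{k-1}2^{-r-1}\,(I-\xi_r\xi_r^*)(2^{k-r}t)\;\xi_k(t).$$
From the first row, and from $h_k=2|p_k|^2-1$, we obtain
$$p_k'=in\big(a_kp_k-\tfrac14\beta_kq_k\big),\qquad h_k'=\tfrac n2\operatorname{Im}(\beta_k\sigma_k),\tag{14}$$
where
$$a_k(t)=\sum_{r=0}^{k-1}2^{-r-1}|q_r(2^{k-r}t)|^2,\qquad\beta_k(t)=\sum_{r=0}^{k-1}2^{-r}\,\overline{\sigma_r(2^{k-r}t)}.$$
Clearly $0\le a_k\le1$, $\mathbb E\,a_k\to1/2$ and $|\beta_k|\le2$. Since $\sigma_0=1$ and $\sigma_1$ is purely imaginary, $\operatorname{Re}\beta_k\ge1/2$ for $k\ge1$. Hence
$$|p_k'|/n\ge|q_k|/8-|p_k|\qquad(k\ge1).\tag{15}$$

For $r\le k$ we have
$$|\beta_k(t)-\beta_r(2^{k-r}t)|\le2^{1-r}.\tag{16}$$
So $\beta_k$ converges in distribution to a bounded random variable $\beta$. The sum in Theorem 4 is $\beta_k$, so $\kappa$ exists and equals $\mathbb E|\beta|$.

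For $r\ge1$, the frequencies of the $r$th term of $\beta_k$ are odd multiples of $2^{k-r}$. The terms of $\beta_k$ are therefore orthogonal, and
$$\mathbb E\beta=1,\qquad\mathbb E|\beta|^2=S:=\sum_{r\ge0}4^{-r}s_r,\qquad\text{where } s_r=\mathbb E|\sigma_r|^2.$$
The function $e^{i2^rt}\sigma_r$ has only positive frequencies. So (13) gives $s_{r+1}=1-\mathbb E h_{r+1}^2=1-s_r/2$; this is Littlewood's fourth-moment recursion. Hence $S=1+\frac14(\frac43-\frac S2)$, that is, $S=32/27$. This proves $1\le\kappa\le\sqrt{32/27}$.

### 3.2. Joint equidistribution

Rodgers [9] proved that $U_k(t)$ equidistributes in $U(2)$. We need a joint version. The proof below adapts his transfer operator and his parity argument.

**Proposition 9.** *The triple $(t,\beta_k,(h_k,\sigma_k))$ converges in distribution to a triple $(t,\beta,(h,\sigma))$ with independent components, where $(h,\sigma)$ is uniform on $S^2$.*

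Thus $h$ is uniform on $[-1,1]$, and $\sigma=\sqrt{1-h^2}\,e^{i\Theta}$ with an independent uniform angle $\Theta$.

*Proof.* We first show that $(t,2^kt,U_k(t))$ equidistributes in $(\mathbb R/2\pi\mathbb Z)^2\times PU(2)$. Write $z=e^{it}$. By the Peter–Weyl theorem, it suffices to prove
$$\mathbb E\big[z^{b+c2^k}\pi(U_k(t))\big]\to0\tag{17}$$
for integers $b,c$ and irreducible representations $\pi$ of $PU(2)$, not all trivial. This is clear if $\pi$ is trivial.

Otherwise $\pi$ acts on binary forms of some degree $2\ell\ge2$ by
$$(\pi(g)F)(X,Y)=(\det g)^{-\ell}F((X,Y)g),$$
and it is unitary for a suitable inner product. The operator $\pi_z=\pi(U(t))$ is a Laurent polynomial in $z$ with exponents in $[-\ell,\ell]$.

Fix $d\ge\max(\ell,|b|)$. On the finite-dimensional space of form-valued Laurent polynomials $f(z)$ with exponents in $[-d,d]$, define $L$ by
$$(Lf)(z^2)=\tfrac12\big(\pi_zf(z)+\pi_{-z}f(-z)\big).$$
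Then $\mathbb E[z^{c2^k}\pi(U_k)f]=\mathbb E[z^cL^kf]$. So (17) follows if every eigenvalue of $L$ has modulus less than $1$.

Suppose that $Lf=\lambda f$ with $f\ne0$ and $|\lambda|\ge1$. The function $\pi_zf(z)$ has the same $L^2$ norm as $f$, and its even part is $\lambda f(z^2)$. Hence its odd part vanishes. Writing $f=\sum_jf_j(z)X^{2\ell-j}Y^j$, we get
$$\sum_{j=0}^{2\ell}z^jf_j(z)(X+Y)^{2\ell-j}(X-Y)^j=(-2)^\ell\lambda\,z^\ell f(z^2;X,Y).\tag{18}$$
The forms on the left are linearly independent. So all exponents in $f_j$ are congruent to $\ell-j$ modulo $2$. Consequently, the coefficient of each power of $z$ in $f$ is either even or odd in $Y$.

Let $z^eF(X,Y)$ be the lowest term of $f$, and suppose that $e<0$. Only indices $j\le\ell-1$ contribute to $z^{\ell+2e}$ on the left of (18). So $(X+Y)^{\ell+1}$ divides $F$. By parity, so does $(X-Y)^{\ell+1}$. This is impossible in degree $2\ell$. In the same way, the highest exponent of $f$ cannot be positive, since then only indices $j\ge\ell+1$ would contribute.

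Thus $f$ does not depend on $z$. Then (18) forces $f_j=0$ for $j\ne\ell$, and says that $(X^2-Y^2)^\ell$ is a multiple of $X^\ell Y^\ell$. This contradiction proves (17).

Now fix $r$ and put $\theta=2^{k-r}t$. We have $U_k(t)=U_r(\theta)U_{k-r}(t)$. By the first part and the invariance of Haar measure, $(t,\theta,U_k(t))$ equidistributes as $k\to\infty$. So $t$, $\beta_r(\theta)$ and $(h_k,\sigma_k)$ are asymptotically independent, and the last is asymptotically uniform on $S^2$. Let $r\to\infty$ and use (16). ∎

### 3.3. The modulus is nowhere locally flat

Let $\mathcal F$ be the closure, under locally uniform convergence on $\mathbb C$, of the set of functions
$$s\mapsto h_k(t+s/2^k),\qquad k\ge1,\ t\in\mathbb R.$$
These functions are bounded by $e^{|\operatorname{Im}s|}$, so $\mathcal F$ is compact.

**Lemma 10.** *The family $\mathcal F$ contains no constant function.*

*Proof.* Each $h_k$ with $k\ge1$ is nonconstant. So a constant $\eta\in\mathcal F$ would be a limit of $h_k(t_k+s/n)$ along a sequence of $k$ tending to infinity. Pass to a subsequence along which $\xi_{k-1}(t_k+s/n)$ and $\xi_{k-2}(t_k+s/n)$ converge locally uniformly on $\mathbb C$, and $e^{int_k/2}\to e^{i\theta}$.

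Let $H(s)$ and $Y(s)$ be the limits of $h_{k-2}$ and $-\operatorname{Im}\sigma_{k-1}$ at $t_k+s/n$. By (13), for real $s$ the limit of $\sigma_{k-1}$ is $H-iY$, and
$$\eta=H(s)\cos(s/2+\theta)+Y(s)\sin(s/2+\theta).$$
Hence $H(2\pi j-2\theta)=(-1)^j\eta$ for all $j\in\mathbb Z$. This alternation is a limiting form of [4, Lemma 3.1].

We have $|H^{(r)}|\le4^{-r}$ on $\mathbb R$. Taking the $r$th difference with step $2\pi$ gives $2^r|\eta|\le(\pi/2)^r$ for every $r$. So $\eta=0$.

The entire function $H(2\pi s-2\theta)$ now vanishes on $\mathbb Z$ and is bounded by $e^{\pi|\operatorname{Im}s|/2}$. By Carlson's theorem, $H\equiv0$. Hence $Y\equiv0$ as well.

Thus $\sigma_{k-1}$ tends to $0$, and the limit of $h_{k-1}$ is identically $1$ or identically $-1$. After replacing $t_k$ by $t_k+\pi$ if necessary, it is $-1$. Then $p_{k-1}(t_k+s/n)$ tends to $0$ locally uniformly on $\mathbb R$. Its second derivative in $s$ is bounded, so its first derivative also tends to $0$. This contradicts (15). ∎

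**Corollary 11.** *There is an absolute constant $C$ such that, for all $k\ge1$ and every closed interval $J$ of length $2/n$:*

1. *$h_k'$ has at most $C$ zeros in $J$, counted with multiplicity;*
2. *$\frac1{|J|}\int_J\log^2|h_k-\eta|\,dt\le C$ for all $\eta\in[-1,1]$.*

*Proof.* The families $\{f':f\in\mathcal F\}$ and $\{f-\eta:f\in\mathcal F,\ |\eta|\le1\}$ are compact. By Lemma 10, they do not contain $0$. So it suffices to bound the number of zeros in $[-1,1]$, and the integral $\int_{-1}^1\log^2|g_\nu|$, along any convergent sequence $g_\nu\to g\not\equiv0$.

Choose $R>1$ such that $g$ has no zero on $|s|=R$. By Hurwitz's theorem, for large $\nu$ we can write $g_\nu=\Pi_\nu u_\nu$. Here $\Pi_\nu$ is a monic polynomial of fixed degree with zeros in $|s|<R$, and $|u_\nu|$ is bounded above and below on $|s|\le R$, uniformly in $\nu$. Both bounds follow. ∎

## 4. Proofs of Theorems 3, 4 and 5

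By (1), $|Q_k(e^{it})|=|P_k(e^{i(t+\pi)})|$, and the zeros of $Q_k$ inside the unit circle correspond to those of $P_k$ outside it. In view of Corollary 2, it suffices to treat $P_k$.

### Proof of Theorem 3

Let $Z_k$ be the number of zeros of $P_k$ in the open disk. The mean of $\operatorname{Re}\frac z{z-\alpha}$ over $|z|=1$ is $1$, $\frac12$ or $0$, according as $|\alpha|<1$, $|\alpha|=1$ or $|\alpha|>1$. By Corollary 2 and (14),
$$Z_k+O(1)=\mathbb E\operatorname{Im}\frac{p_k'}{p_k},\qquad\operatorname{Im}\frac{p_k'}{p_k}=n\Big(a_k-\frac14\operatorname{Re}\frac{\beta_k\sigma_k}{1+h_k}\Big).\tag{19}$$

Fix $0<\varepsilon<10^{-3}$. On the circle $\mathbb R/2\pi\mathbb Z$, let
$$E=\{|p_k|<\varepsilon\},\qquad E'=\{|p_k|<2\varepsilon\}.$$
Since $|p_k|^2=(1+h_k)/2$, Proposition 9 shows that their measures tend to $2\pi\varepsilon^2$ and $8\pi\varepsilon^2$.

*The complement of $E$.* Here $\beta_k\sigma_k/(1+h_k)$ is bounded in terms of $\varepsilon$. Its integral over this set tends to $0$ by Proposition 9, because $\Theta$ is uniform and independent of $(\beta,h)$. So the complement of $E$ contributes
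$$n\big(\tfrac12+O(\varepsilon^2)+o(1)\big)$$
to the mean in (19).

*The set $E$.* Use the variable $s=nt$ and put $p(s)=p_k(s/n)$, so that $|p'|\le1$ and $|p''|\le1$. On $E'$, (15) gives $|p'|\ge1/10$. Hence on $E'$
$$(|p|^2)''\ge2|p'|^2-2|p|\,|p''|\ge1/100.\tag{20}$$
So each component of $E'$ contains at most one component of $E$. If it contains one, its length in $s$ is at least $2\varepsilon$, because $|p'|\le1$. Therefore $E$ has at most $(4\pi\varepsilon+o(1))n$ components.

Let $J$ be a component of $E$, and fix $s_0\in J$. By (20), its length in $s$ is at most $\sqrt{800}\,\varepsilon<1/10$. So $|p'(s)-p'(s_0)|<|p'(s_0)|$ on $J$, and $\operatorname{Re}(p(s)/p'(s_0))$ is strictly increasing there.

After removing at most one point, $J$ therefore consists of at most two intervals, on each of which $p$ stays in an open half-plane bounded by a line through $0$. The argument of $p$ changes by at most $\pi$ on each of them. Thus
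$$\Big|\int_J\operatorname{Im}(p'/p)\,ds\Big|\le2\pi .$$
So $E$ contributes at most $(4\pi\varepsilon+o(1))n$ in absolute value to the mean in (19).

Letting $k\to\infty$ and then $\varepsilon\to0$ gives $Z_k/n\to1/2$. ∎

### Proof of Theorem 4

The assertions about $\kappa$ were proved in §3.1. For the count we use a deterministic form of the Kac–Rice argument. Fix $I$ and $0<\delta<1$. Note that $N_k(I,y)$ is the number of solutions of $h_k=y$ in $I$.

*Step 1: averaging over the level.* Let $\varphi\ge0$ be continuous, with support in $[-\delta,\delta]$ and integral $1$. Change variables on each interval where $h_k$ is monotone, and use (14):
$$\int\varphi(y-\eta)N_k(I,y)\,dy=\int_I\varphi(h_k-\eta)\,|h_k'|\,dt=\frac n2\int_I\varphi(h_k-\eta)\,|\operatorname{Im}(\beta_k\sigma_k)|\,dt.$$
In the limit of Proposition 9, $h$ has density $1/2$ on $[-1,1]$, and
$$\mathbb E\big[\,|\operatorname{Im}(\beta\sigma)|\ \big|\ h=y\big]=\frac2\pi\,\kappa\sqrt{1-y^2}.$$
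Therefore
$$\int\varphi(y-\eta)N_k(I,y)\,dy=\frac{\kappa n|I|}{2\pi}\int_{-1}^1\varphi(y-\eta)\sqrt{1-y^2}\,dy+o(n).\tag{21}$$
This is uniform in $\eta$, because the translates of $\varphi$ are equicontinuous.

*Step 2: few critical values lie near any level.* Let $c_k(\eta)$ be the number of zeros of $h_k'$ in a period, with multiplicity, at which $|h_k-\eta|\le\delta$. Since $|h_k''|\le n^2$, we have $|h_k-\eta|\le2\delta$ within distance $\sqrt\delta/n$ of each such zero. By Corollary 11, these neighbourhoods cover no point more than $C$ times, counting multiplicity. Hence
$$c_k(\eta)\,\frac{2\sqrt\delta}n\le C\operatorname{meas}\{|h_k-\eta|\le2\delta\}\le C\big(4\pi\delta+o(1)\big).$$
The last bound is uniform in $\eta$, because the limiting distribution function of $h_k$ is continuous. Thus
$$c_k(\eta)\le\big(2\pi C\sqrt\delta+o(1)\big)n.\tag{22}$$

*Step 3: removing the average.* Let $|y-\eta|\le\delta$, and cut $I$ at the critical points of $h_k$. Each open piece contributes equally to $N_k(I,y)$ and $N_k(I,\eta)$, unless the value of $h_k$ at one of its endpoints lies in $[\eta-\delta,\eta+\delta]$. Allowing also for solutions at the endpoints, we get
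$$|N_k(I,y)-N_k(I,\eta)|\le3\big(c_k(\eta)+2\big).$$
Combine this with (21) and (22), and let $k\to\infty$ and then $\delta\to0$. This proves the formula for fixed $I$, uniformly in $\eta$.

Uniformity in $I$ follows from monotonicity in $I$, by approximating its endpoints from a finite grid. Counting multiplicities adds at most $c_k(\eta)$ solutions, which is negligible by (22). ∎

### Proof of Theorem 5

An interval $I$ with $|I|\ge2/n$ can be covered by intervals of length $2/n$ whose total length is at most $2|I|$. By Corollary 11,
$$\frac1{|I|}\int_I\log^2|h_k-\eta|\,dt\le2C\qquad(|\eta|\le1).$$

Take $\eta=-1$. Since $|P_k|^2=n(1+h_k)$, the Cauchy–Schwarz inequality gives $M_0(P_k,I)\ge e^{-\sqrt{C/2}}\sqrt n$.

Take $\eta=0$ and $I=[0,2\pi]$. The functions $\log|h_k|$ are bounded in $L^2$, and hence uniformly integrable. By Proposition 9,
$$\mathbb E\log|h_k|\to\frac12\int_{-1}^1\log|y|\,dy=-1.$$
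Since $|P_k|^2-n=nh_k$, this gives $M_0(|P_k|^2-n,[0,2\pi])\sim n/e$. ∎
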